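\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\logit}{logit}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
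\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box$\vskip 0.3cm}
\allowdisplaybreaks

\begin{document}
\title{\bf Classification of curved fronts of bistable reaction-diffusion equations in spatially periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify fronts of spatially periodic bistable equations in $\R^N$, $N\ge2$, assuming that every direction $e$ carries a pulsating front with speed $c_e>0$. The fronts turn out to be governed by one fully nonlinear elliptic equation, with constant coefficients, for their arrival time. If the surface $\{e/c_e\}$ has positive curvature, all fronts are in bijection with the Lipschitz solutions of this equation and, up to shifts in time, with the probability measures on the surface. Transition fronts correspond exactly to the measures supported in an open half-space. Without this curvature assumption, the same classification holds for the fronts whose directions lie in a given admissible set. All these fronts are increasing in time and asymptotically stable. They include conical fronts and fronts with infinitely many facets.
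\vskip 0.1cm
\noindent\textit{Keywords. Pulsating front; Curved front; Transition front; Periodic medium; Classification; Stability.}
\end{abstract}

\section{Introduction}

This paper deals with entire solutions of
\be\label{eq}
u_t-\Delta u=f(x,u),\quad (t,x)\in\R\times\R^N,\quad N\ge2,
\ee
where the reaction term satisfies
\begin{itemize}
\item[(F1)] $f$ is of class $C^\infty$;
\item[(F2)] $f$ is $\Z^N$-periodic in $x$ (any other lattice would do);
\item[(F3)] $f(x,0)=f(x,1)=0$, and there are $\lambda>0$ and $u_*\in(0,1/2)$ such that $f_u(x,u)\le-\lambda$ whenever $u\le u_*$ or $u\ge1-u_*$.
\end{itemize}

Let us start with the homogeneous unbalanced bistable equation. Besides the planar front of Fife and McLeod \cite{FM}, it has V-shaped, conical and pyramidal fronts \cite{HMR,NT,T1}, fronts attached to general convex sets \cite{T2}, and fronts whose shape changes in time \cite{GW2,H}. All of them are transition fronts in the sense of Berestycki and Hamel \cite{BH,H}. Guo and K.~Wang \cite{GW2} characterized those whose interfaces have finitely many facets, and raised the problem of a general classification. For related equations, large families of entire solutions are described by measures. We refer to \cite{GWZ,HN} for the Fisher-KPP equation, to \cite{MRR} for travelling graphs of the forced mean curvature flow, and to \cite{GS} for the Burgers equation.

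In a periodic medium, the role of planar fronts is played by the following solutions. We write $\T^N=\R^N/\Z^N$.

\begin{definition}
A pulsating front with direction $e\in\mathbb{S}^{N-1}$ and speed $c_e$ is an entire solution $U_e(x\cdot e-c_et,x)$ of \eqref{eq}, where $U_e:\R\times\T^N\to(0,1)$ satisfies $U_e(-\infty,\cdot)=1$ and $U_e(+\infty,\cdot)=0$ uniformly.
\end{definition}

Sufficient conditions for their existence are given in \cite{DHZ,D,GR,X}, and a counterexample in \cite{Z}. As in \cite{GLLW,GW1}, we assume throughout that
\begin{itemize}
\item[(H)] for every $e\in\mathbb{S}^{N-1}$, there is a pulsating front with speed $c_e>0$.
\end{itemize}
Then $c_e$ is unique, $U_e$ is unique up to shifts, and it has negative derivative in its first variable. With the normalization $U_e(0,0)=1/2$, the map $e\mapsto(c_e,U_e)$ is continuous into $\R\times L^\infty$, see \cite{BH,G}.

Under this assumption, Guo, Li, Liu and Wang \cite{GLLW} constructed V-shaped fronts in the plane from two pulsating fronts, and proved their uniqueness and stability. They also obtained a front in which three pulsating fronts merge into two. Guo and H.~Wang \cite{GW1} constructed fronts in $\R^N$ with a fixed polyhedral shape. These results concern finitely many directions, and uniqueness holds within a class with prescribed asymptotics. Our aim is to determine all fronts, with no assumption on the shape of their interfaces.

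\begin{definition}\label{front}
A front is an entire solution $0<u<1$ of \eqref{eq} for which there is a Lipschitz function $\tau:\R^N\to\R$, called an arrival time, such that
\be\label{arr}
u(t,x)\to1\ \hbox{ as }t-\tau(x)\to+\infty,\qquad u(t,x)\to0\ \hbox{ as }t-\tau(x)\to-\infty,
\ee
uniformly.
\end{definition}

The arrival time is determined up to a bounded function. Every transition front connecting $0$ and $1$ is a front in this sense, see Section~\ref{s42}.

For $q\ne0$, set
$$H(q)=|q|\,c_{q/|q|},\qquad U(\zeta,x;q)=U_{q/|q|}(\zeta/|q|,x),\qquad \Sigma=\{H=1\}=\{e/c_e;\ e\in\mathbb{S}^{N-1}\},$$
and $H(0)=0$. The function $H$ is smooth away from $0$ (Lemma~\ref{lin}). The pulsating fronts are the functions $U(p\cdot x-t,x;p)$ with $p\in\Sigma$. We say that $\Sigma$ has positive curvature at $p$ if $D^2H(p)$ is positive definite on the tangent space.

\begin{definition}
A nonempty compact set $E\subset\Sigma$ is admissible if
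\begin{itemize}
\item[\rm(A1)] $\Sigma$ has positive curvature at every point of $E$;
\item[\rm(A2)] $H<1$ on $(\conv E)\setminus E$;
\item[\rm(A3)] $\nabla H(p)\cdot(p'-p)<0$ for all distinct $p,p'\in E$.
\end{itemize}
\end{definition}

For two non-opposite directions in the plane, (A2) and (A3) are the conditions imposed on the angles in \cite{GLLW}. Every medium has admissible sets with nonempty interior in $\Sigma$: take a small neighbourhood of a point of $\Sigma$ farthest from the origin. If $\Sigma$ has positive curvature everywhere, it bounds a strictly convex body, so $\Sigma$ itself is admissible.

To an admissible set we attach in Section~\ref{s22} a smooth, convex, uniformly elliptic operator $F$ and the \emph{effective equation}
\be\label{eff}
F(D^2T,\nabla T)=0.
\ee
For $D^2T$ small and $\nabla T$ near $E$, it agrees to first order with
$$H(\nabla T)-{\rm tr}\big(A(\nabla T)D^2T\big)=1,$$
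where $A$ is an effective diffusion matrix given by a cell problem. Let $\cT_E$ be the set of solutions of \eqref{eff} in $\R^N$ whose gradient takes values in $\conv E$. Our first result produces a front from each of them.

\begin{theorem}\label{th1}
Let $E$ be admissible and $T\in\cT_E$. Then $T$ is concave, $\inf|D^2T|=0$, and there is a unique front $V_T$ with arrival time $T$ such that
\be\label{fol}
\lim_{\eta\to0}\ \sup_{t\in\R,\ |D^2T(x)|\le\eta}\big|V_T(t,x)-U\big(T(x)-t,x;\nabla T(x)\big)\big|=0.
\ee
Moreover, $\partial_tV_T>0$.
\end{theorem}

The main result is that there are no other fronts. Let $d_E(z)=\max_{p\in E}p\cdot z$. We denote by $\cF_E$ the set of \emph{fronts with directions in $E$}, that is, of fronts such that
\be\label{FE}
\tau(x+z)-\tau(x)\le d_E(z)+o(|z|)\quad\hbox{as }|z|\to\infty,\hbox{ uniformly in }x.
\ee
Sets of functions carry the topology of locally uniform convergence. The set $\cP(E)$ of probability measures on $E$ carries the weak topology.

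\begin{theorem}\label{th2}
Let $E$ be admissible. Then $T\mapsto V_T$ is a homeomorphism from $\cT_E$ onto $\cF_E$. Furthermore, there is a homeomorphism $\nu\mapsto T_\nu$ from $\cP(E)$ onto $\{T\in\cT_E;\ T(0)=0\}$, and
\be\label{blow}
\lim_{R\to+\infty}\frac{T_\nu(Rx)}{R}=\min_{p\in\supp\nu}p\cdot x.
\ee
Thus, with $V_\nu=V_{T_\nu}$, every $u\in\cF_E$ equals $V_\nu(t-s,x)$ for exactly one pair $(s,\nu)\in\R\times\cP(E)$.
\end{theorem}

When $E=\Sigma$, condition \eqref{FE} can be dropped and the classification is complete.

\begin{theorem}\label{th3}
Assume that $\Sigma$ has positive curvature everywhere. Then the fronts of \eqref{eq} are exactly the functions $V_\nu(t-s,x)$ with $(s,\nu)\in\R\times\cP(\Sigma)$. The transition fronts connecting $0$ and $1$ are exactly those for which $\supp\nu$ lies in an open half-space $\{p\cdot e_0>0\}$.
\end{theorem}

\begin{remark}\label{rem}{\rm
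The assumption of Theorem~\ref{th3} holds in homogeneous media and is preserved by small periodic perturbations of $f$ (Remark~\ref{open}). Some convexity is needed: the speeds $c_e$ can depend very irregularly on $e$ \cite{DG}, and the necessary condition of \cite{GLLW} excludes V-shaped fronts whose two directions violate (A2). We do not classify the fronts whose directions form a non-admissible set, such as the reversed fronts of \cite{GW1}. Note also that \cite{GLLW,GW1} need neither (A1) nor the full smoothness of $f$.}
\end{remark}

The fronts of permanent shape can be read off from the measure.

\begin{corollary}\label{cor}
Let $E$ be admissible, $\nu\in\cP(E)$, $k\in\R^N\setminus\{0\}$ and $a\in\R$. Then $T_\nu(\cdot+k)=T_\nu+a$ if and only if $\supp\nu\subset\{p\cdot k=a\}$. For $k\in\Z^N$, this is also equivalent to $V_\nu(t+a,x+k)\equiv V_\nu(t,x)$.

If $\supp\nu=\{p_1,\dots,p_n\}$, there are constants $a_i$ such that $T_\nu(x)-\min_i(p_i\cdot x+a_i)$ is bounded and tends to $0$ as the gap between the two smallest of the numbers $p_i\cdot x+a_i$ tends to $+\infty$.
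\end{corollary}

Under the assumption of Theorem~\ref{th3}, the only fronts of permanent shape in the plane are therefore those with one or two directions. For $N\ge3$, a hyperplane meeting $\{H<1\}$ cuts $\Sigma$ along an $(N-2)$-sphere. The measures with this support give an infinite-dimensional family of conical fronts, all with the same asymptotic cone.

Finally, all these fronts are stable.

\begin{theorem}\label{th4}
Let $E$ be admissible and $T\in\cT_E$. If $0\le u_0\le1$ and $u_0(x)-V_T(0,x)\to0$ as $|x|\to\infty$, then the solution of \eqref{eq} with initial value $u_0$ satisfies $\|u(t,\cdot)-V_T(t,\cdot)\|_{L^\infty(\R^N)}\to0$ as $t\to+\infty$.
\end{theorem}

The difficulty is that \eqref{eff} describes \eqref{eq} only where the interface is almost flat. Corners of curvature of order one persist for all times, and there the error is of order one. We regularize $T$ on a scale which varies in time, by a mollification for supersolutions and by an inf-convolution for subsolutions. The convexity of $F$ then makes the errors integrable over time intervals of arbitrary length (Proposition~\ref{bar}). Several tools are borrowed. Profiles depending on the normal direction are used in \cite{GLLW}, correctors in \cite{BS}, and mollification of convex equations in Krylov's error estimates \cite{K}. The treatment of the tails goes back to \cite{FM}, and the sliding argument is that of \cite{BH}. The measure $\nu$ is the law of the limiting gradient along the optimal diffusion of stochastic control \cite{FS}, and its use is inspired by the duality of stochastic optimal transport \cite{MT}.

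The paper has three more sections. Section~2 introduces and studies the effective equation. In Section~3, we construct the sub- and supersolutions and prove Theorem~\ref{th1}. Classification and stability are proved in Section~4.

\section{The effective equation}

An admissible set $E$ is fixed from now on. The letters $c$ and $C$ denote positive constants. We write $\langle z\rangle=\sqrt{1+|z|^2}$, $A:M={\rm tr}(AM)$ and $\cN u=u_t-\Delta u-f(x,u)$. We let $\rho$ be the standard radial mollifier and $\rho_r$ its rescaling to the ball of radius $r$. We fix a smooth function $\beta:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$.

\subsection{Preliminaries}

For $q\neq0$, let $\cD=\nabla_x+q\partial_\zeta$. The profile $U$ solves $HU_\zeta+\cD^2U+f(x,U)=0$ on $\R\times\T^N$. The linearized operator is
$$\cL\psi=-H\psi_\zeta-\cD^2\psi-f_u(x,U)\psi.$$
Under the covering map $(t,x)\mapsto(q\cdot x-Ht,x)$, it becomes $\partial_t-\Delta-f_u$, so local parabolic estimates apply. A lattice translation by $k$ changes the time of a lift by $q\cdot k/H$. Hence the strong maximum principle and the Harnack inequality hold on $\R\times\T^N$ in their elliptic form. In the two \emph{tails}, where $|\zeta|$ is so large that $f_u(x,U)\le-\lambda$, the maximum principle holds for bounded functions.

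We call a function of $(\zeta,x,q)$ \emph{decaying} if it is smooth, and if it and all its derivatives are $O((U(1-U))^\gamma)$ for every $\gamma\in(0,1)$. All estimates are locally uniform in $q$.

\begin{lemma}\label{lin}
{\rm(i)} All derivatives of $U$ in $(\zeta,x)$ are $O(U(1-U))$, and $-U_\zeta\ge cU(1-U)$.

{\rm(ii)} A bounded function $\psi$ with $\cL\psi\ge0$ is a multiple of $U_\zeta$.

{\rm(iii)} $H$ and $U$ are smooth in $q\ne0$, and $U_q$ is decaying. For each decaying $g$, there are a unique decaying $\psi$ and a unique smooth $a(q)$ such that
\be\label{bord}
\cL\psi+aU_\zeta=g,\qquad\psi(0,0)=0.
\ee
\end{lemma}

\begin{proof}
(i) The functions $U$ and $1-U$ are positive solutions of linear equations with smooth bounded coefficients. The upper bounds follow from the Harnack and Schauder estimates. For $\gamma>0$ and $\zeta\to+\infty$,
\be\label{pow}
\cL(U^\gamma)=\big((\gamma-1)f_u(x,0)+O(U)\big)U^\gamma-\gamma(\gamma-1)U^{\gamma-2}|\cD U|^2.
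\ee
Thus $U+U^{3/2}$ is a subsolution for large $\zeta$. Since $\cL U_\zeta=0$, we get $-U_\zeta\ge cU$ there. The other tail is symmetric.

(ii) Let $m$ be the least number such that $\psi+m|U_\zeta|\ge0$ on the compact region between the tails. The inequality extends to the tails, and equality holds somewhere. The strong maximum principle gives the result.

(iii) Take a compactly supported $Q(\zeta)\ge0$ with $Q-f_u(x,U)\ge\lambda$. On bounded continuous functions, $\cL+Q$ has a bounded inverse, and $(\cL+Q)^{-1}Q$ is compact by local estimates and decay in the tails. So \eqref{bord} is a Fredholm problem of index $0$ for $(\psi,a)$. By (ii), applied to $\pm\psi$, its kernel is trivial. Hence it is uniquely solvable, and
\be\label{apr}
\|\psi\|_\infty+|a|\le C\|g\|_\infty.
\ee
The constant is locally uniform in $q$. Otherwise, the maximum principle in the tails and a compactness argument would produce a nontrivial kernel. Local estimates bound each $C^k$ norm of $\psi$ by some $C^{k'}$ norm of $g$.

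Let primes denote quantities at a point $q'$ near $q$. The function $\psi=U'-U$ vanishes at $(0,0)$ and satisfies
$$\cL\psi-(H'-H)U_\zeta=(H'-H)\psi_\zeta+(\cD'^2-\cD^2)U'+O(\psi^2).$$
By continuity and interpolation, $\psi\to0$ in every $C^k$ norm as $q'\to q$. Then \eqref{apr} and local estimates show that $H'-H$ and $\|\psi\|_{C^k}$ are $O(|q'-q|)$. Applied once more, they show that the difference quotients converge in every $C^k$ norm to the solution of
\be\label{Uq}
\cL U_{q_i}-H_{q_i}U_\zeta=2\cD_iU_\zeta,\qquad U_{q_i}(0,0)=0.
\ee
In the same way, if $g$, $U$ and $H$ are $j$ times continuously differentiable in $q$, in all $C^k$ norms, then so is the solution of \eqref{bord}. Smoothness follows from \eqref{Uq} by induction. Finally, by \eqref{pow}, $\cL(U^\gamma)\ge cU^\gamma$ for large $\zeta$ if $\gamma<1$, and similarly for $(1-U)^\gamma$. These barriers give the decay of $\psi$, and inductively that of its derivatives.
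\end{proof}

\begin{remark}\label{open}{\rm
Let $f_1$ be smooth and periodic, with $f_1(x,0)=f_1(x,1)=0$. Problem \eqref{bord} defines an isomorphism of parabolic H\"older spaces, uniformly for $|q|=1$. By the implicit function theorem, (H) holds for $f+\eps f_1$ when $\eps$ is small. The proof above, with $\eps$ as an additional parameter, shows that $H$ is smooth in $(q,\eps)$. So positive curvature of $\Sigma$ persists.}
\end{remark}

By Lemma~\ref{lin}, there are symmetric matrices $A^0(q)$ and $\chi^0(\zeta,x;q)$, the latter decaying, which solve the cell problem
\be\label{cell}
\cL\chi^0_{ij}+A^0_{ij}U_\zeta=\delta_{ij}U_\zeta+\cD_iU_{q_j}+\cD_jU_{q_i}.
\ee

\begin{lemma}\label{pos}
If $k\ne0$ and $k\cdot\nabla H(q)=0$, then $a:=k\cdot A^0(q)k>0$.
\end{lemma}

\begin{proof}
Define $\Pi z=\cL(U_\zeta z)/U_\zeta=-Hz_\zeta-\cD^2z-2\cD\log|U_\zeta|\cdot\cD z$, and take $z=k\cdot U_q/U_\zeta$. By \eqref{Uq}, $\Pi z=2k\cdot\cD\log|U_\zeta|$. By \eqref{cell},
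$$\Pi(k\cdot\chi^0k/U_\zeta)+a=|k|^2+2k\cdot\cD z+z\Pi z=|k+\cD z|^2+\Pi(z^2/2).$$
The function $Y=k\cdot\chi^0k-U_\zeta z^2/2$ is bounded, since $U_q$ is decaying, and $\cL Y=U_\zeta(|k+\cD z|^2-a)$. If $a\le0$, Lemma~\ref{lin}(ii) applied to $-Y$ gives $\cD z=-k$. The equation for $z$ then gives $z_\zeta=0$. Hence $\nabla_xz=-k$, which contradicts periodicity.
\end{proof}

\subsection{Construction of the operator}\label{s22}

We use twice the following smoothing device, taken from \cite{Gh}. Let $\Gamma$ be a convex function which is smooth with positive definite Hessian in a neighbourhood of a compact set. Let $\eta$ be a cut-off function supported in this neighbourhood and equal to $1$ near the set. For small $r$, the function
\be\label{sm}
\eta\Gamma+(1-\eta)\big(\rho_r*\Gamma+r\langle\cdot\rangle\big)
\ee
is smooth, has positive definite Hessian everywhere, is not smaller than $\Gamma$, and equals $\Gamma$ near the set.

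\begin{lemma}
There is a compact convex set $K$, with $0$ in its interior and with smooth positively curved boundary, whose gauge function $\hat H$ satisfies $\hat H\ge H$ in $\R^N$ and $\hat H=H$ near $E$.
\end{lemma}

\begin{proof}
On $\Sigma$, one has $\nabla H(p)\cdot p=1$. By (A1) and (A3), $E$ has an open neighbourhood $E_1$ in $\Sigma$ such that $\nabla H(p)\cdot p'\le1$ for $p,p'\in E_1$. Let $K_0$ be the convex hull of a small compact neighbourhood of $E$ in $\Sigma$ and of a small ball centred at $0$. If $q\in K_0$ lies in the open cone over $E_1$, then $H(q)=\nabla H(q/H(q))\cdot q\le1$. The other points of $K_0$ are close to the part of $\conv(E\cup\{0\})$ outside this cone. That part is compact, and $H<1$ on it by (A2). So $K_0\subset\{H\le1\}$, and the gauge of $K_0$ is at least $H$, with equality near $E$. Apply \eqref{sm} to the square of this gauge and to the set $E$. Then let $K$ be the set where the resulting function is at most $1$.
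\end{proof}

If $E=\Sigma$, then $\hat H=H$. In general $(\conv E)\cap\partial K=E$, so we can fix $\mu_0>0$ such that
\be\label{mu0}
H(q)=\hat H(q)\quad\hbox{if }\dist(q,\conv E)\le2\mu_0\hbox{ and }\dist(q,\partial K)\le2\mu_0.
\ee
We denote by $d(z)=\max_{q\in K}q\cdot z$ the support function of $K$.

Next, we modify the profiles away from $\Sigma$ in two ways. First, let $s(q)=C_*(1-H(q))$ and
$$W=U(\zeta+s,x;q),\quad\chi_{ij}=\big(\chi^0_{ij}+\tfrac12(s_{q_i}U_{q_j}+s_{q_j}U_{q_i})\big)(\zeta+s,x;q),\quad A=A^0+C_*\nabla H\otimes\nabla H.$$
By \eqref{Uq}, the triple $(W,\chi,A)$ satisfies \eqref{cell} in place of $(U,\chi^0,A^0)$. By Lemma~\ref{pos}, we can fix $C_*$ so large that $A$ is positive definite on $\partial K$. Note that $W=U$ for $q\in\Sigma$.

Second, we remove the singularity at $q=0$. Let $\logit W=\log(W/(1-W))$ and $\beta_0=\beta(2|q|/r_0)$, with $r_0$ small. We replace $\logit W$ by $(1-\beta_0)\logit W-\beta_0\zeta/r_0$, and multiply $\chi$ and $A$ by $1-\beta(|q|/r_0)$. We keep the same notation. Set
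$$\omega=W(1-W),\qquad H_*=-\big(\cD^2W+f(x,W)\big)/W_\zeta.$$
For $|q|\ge r_0$, one has $H_*=H(q)$. For $|q|\le r_0$, Lemma~\ref{lin}(i) gives $|\cD^2W+f|\le C\omega$ and $-W_\zeta\ge c\omega/r_0$, with constants independent of $r_0$. We fix $r_0$ so that $|H_*|\le1/2$ and $\hat H\le1/2$ for $|q|\le2r_0$. For bounded $q$, the function $-W_\zeta$ is comparable to $\omega$, and $\omega\le Ce^{-c|\zeta|}$. Moreover, $\chi$ and all derivatives of $W$ and $\chi$ are $O(\omega^\gamma)$ for every $\gamma<1$. For the modified $W$, this holds because all derivatives of $\logit W$ are $O(e^{\eta|\zeta|})$ for every $\eta>0$.

For a symmetric matrix $M$ and $q\in\R^N$, consider the Bellman operator
$$F_0(M,q)=\max_{p\in\partial K}\big\{\nabla\hat H(p)\cdot q-A(p):M\big\}-1.$$
It is convex, Lipschitz and uniformly elliptic, and $F_0(0,q)=\hat H(q)-1$. It is smooth near $\{0\}\times\partial K$, where the maximum point is unique and nondegenerate. Take a smooth $\phi$ with $\phi(0)=0$, $\phi'(0)=1$, $1/2\le\phi'\le2$ and $\phi''>0$. For small $c$, the function $\phi(F_0+c(\langle M\rangle-1))$ is still convex, Lipschitz and uniformly elliptic. Its Hessian is positive definite near $\{0\}\times\partial K$. We define $F$ by applying \eqref{sm} to this function and this set.

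Thus $F$ is smooth, its derivatives are bounded, $-F_M\ge cI$, its Hessian is positive definite everywhere, and
\be\label{jet}
F(M,q)=\hat H(q)-1-A(q):M+O\big(|M|^2+\dist(q,\partial K)^2\big)\quad\hbox{near }\{0\}\times\partial K.
\ee
The function $G(q)=F(0,q)$ is negative inside $K$ and positive outside. Put
$$\cR=1-H_*+A(q):M.$$
For $q$ bounded and $M$ small, \eqref{jet} and $H\le\hat H$ give
\be\label{RF}
\begin{array}{ll}
\cR\ge c|F|-C|M|^2&\hbox{if }F=F(M,q)\le0,\\[2pt]
\cR=-F+O(F^2+|M|^2)&\hbox{if }F\hbox{ is small and }H(q)=\hat H(q).
\end{array}
\ee

\begin{lemma}\label{cons}
Let $\sigma\ge1$ and $\Lambda=\sigma^{0.01}$. Let $\varphi(t,x)$ be smooth, with $q=\nabla\varphi$ bounded. Assume that $M=D^2\varphi$, $\varphi_t$ and $\Theta:=|\nabla\varphi_t|+|D^2\varphi_t|+|D^3\varphi|+|D^4\varphi|$ are small. Then $\Phi=W+\chi:M$, evaluated at $(\varphi-t,x;q)$, satisfies
$$\cN\Phi=|W_\zeta|\Big\{\cR-\varphi_t+\Lambda\,O\big(|M|(|M|+|\cR|+|\varphi_t|)+\Theta\big)\Big\}+O(\sigma^{-10}).$$
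\end{lemma}

\begin{proof}
Up to errors $O(\omega^\gamma(|M|^2+\Theta))$, the chain rule gives
$$\cN W=W_\zeta(\varphi_t-1+H_*)-\sum_{i,j}M_{ij}\big(\delta_{ij}W_\zeta+2\cD_iW_{q_j}\big).$$
For $|q|\ge2r_0$, the term $\chi:M$ adds $\cL\chi:M+(\varphi_t-1+H)\chi_\zeta:M$, and we use \eqref{cell}. For $|q|\le2r_0$, one has $\cR\ge1/3$, so all terms linear in $M$ are $O(\omega^\gamma|M||\cR|)$. It remains to note that, for $\gamma$ close to $1$,
\be\label{om}
\omega^\gamma\le\Lambda\omega+\sigma^{-10}.
\ee
This is seen by distinguishing $\omega\ge\sigma^{-20}$ from $\omega<\sigma^{-20}$.
\end{proof}

\subsection{Estimates for the effective equation}

We write $F[T]=F(D^2T,\nabla T)$. Subsolutions satisfy $F[T]\le0$. The linearized operator at $T$ is $\cM_T=-a_T:D^2+b_T\cdot\nabla$, where $a_T=-F_M$ and $b_T=F_q$. By convexity,
\be\label{cvx}
\cM_T(Z-T)\le F[Z]-F[T].
\ee
If $\nabla T$, $\nabla Z$ and $D^2Z$ are bounded, one can subtract $c|\nabla(Z-T)|^2$ on the right. Indeed, the gap between the two sides increases along every ray issued from $(D^2Z,\nabla Z)$, and it is quadratic near that point. Taking $Z=0$ in \eqref{cvx} gives
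\be\label{MT}
\cM_TT\ge-G(0)>0\quad\hbox{if }F[T]\ge0.
\ee

\begin{lemma}\label{int}
Let $T$ be an $L$-Lipschitz viscosity solution of \eqref{eff} in $B(x,R)$, $R\ge4$, and let $w=-G(\nabla T)$. Then $T$ is smooth. At $x$, with constants depending on $L$,
$$D^2T\le\frac CRI,\qquad w\ge-\frac CR,\qquad|w|\le C|D^2T|,\qquad|D^jT|\le C_j\Big(|w|+\frac1R\Big)\quad(j\ge2),$$
$$\cM_T\nabla T=0,\qquad c|D^2T|^2\le\cM_Tw\le C|D^2T|^2.$$
\end{lemma}

\begin{proof}
By the regularity theory of convex equations \cite{CC}, $T$ is smooth and its derivatives are bounded at unit distance from the boundary. Differentiating the equation gives the last line. It also gives $\cM_TT_{\xi\xi}\le-cT_{\xi\xi}^2$ for unit vectors $\xi$. Let $\eta(y)=1-4|y-x|^2/R^2$. At a positive maximum of $\eta^2T_{\xi\xi}$ in $B(x,R/2)$, we obtain $c\eta^2T_{\xi\xi}^2\le CT_{\xi\xi}/R$. This proves the first estimate. Next, $w=F[T]-F(0,\nabla T)=-\bar a:D^2T$ with $cI\le\bar a\le CI$. This gives the bounds on $w$ and the case $j=2$. In particular $|\nabla w|\le C(|w|+1/R)$, so $|w|+1/R$ varies by a bounded factor on unit balls. The cases $j>2$ follow from the Schauder estimates for $\nabla T-\nabla T(x)$.
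\end{proof}

Consequently, a Lipschitz solution in $\R^N$ is concave, has gradient in $K$, and satisfies
\be\label{ent}
cw\le|D^2T|\le Cw,\qquad|\nabla w|\le Cw,
\ee
with constants independent of $T$. If it satisfies \eqref{FE}, it belongs to $\cT_E$, because $\nabla T(x)\cdot z\le(T(x)-T(x-sz))/s$ for all $s>0$. The set $\{T\in\cT_E;\ T(0)=0\}$ is compact in $C^\infty_{loc}$.

\begin{lemma}\label{MP}
Let $T$ be a smooth Lipschitz supersolution of \eqref{eff} in an open set $\Omega$, bounded from below. If $h\in C(\overline\Omega)$ grows at most linearly, $\cM_Th\le0$ in $\Omega$ and $h\le0$ on $\partial\Omega$, then $h\le0$. In particular, a Lipschitz subsolution which is below $T$ on $\partial\Omega$ is below $T$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{MT}, $Z=\langle x\rangle+C(T-\inf T)$ satisfies $\cM_TZ\ge1$ for large $C$. For small $\alpha>0$, $e^{\alpha Z}$ is then a positive strict supersolution of $\cM_T$ with exponential growth. So $h-\eta e^{\alpha Z}\le0$ for every $\eta>0$. The last assertion follows from \eqref{cvx}.
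\end{proof}

Since $G(0)<0$, we can fix $c_0>0$ such that $-c_0\langle x\rangle$ is a subsolution.

\begin{lemma}\label{dir}
Let $\Omega\ne\R^N$ be open, with an exterior ball of radius $1$ at each boundary point. Let $g$ be smooth and bounded in $\R^N$, with $|\nabla g|+|D^2g|\le L_1$ and $|g(x)-g(y)|\le L_1+c_0|x-y|$. Then there is an $L$-Lipschitz function $T$ which solves \eqref{eff} in $\Omega$, equals $g$ outside $\Omega$, and satisfies
\be\label{grow}
T\ge\inf g+c_0\big(\dist(\cdot,\partial\Omega)-1\big)^+\quad\hbox{in }\Omega.
\ee
Here $L$ depends only on $L_1$.

Assume in addition that $|T-\tau|\le C_0+\mu\dist(\cdot,\partial\Omega)$ in $\overline\Omega$, where $\tau(x+z)-\tau(x)\le d_E(z)+\mu|z|$ for all $x,z$. Then
\be\label{tr}
T(x+z)-T(x)\le d_E(z)+2\mu|z|+2C_0\quad\hbox{for }x,\ x+z\in\Omega.
\ee
\end{lemma}

\begin{proof}
Let $y\in\partial\Omega$ and let $s(x)$ be the distance to the exterior ball at $y$. Take a concave Lipschitz $\psi$ with $\psi(0)=0$, $\psi'\ge C$ everywhere and $-\psi''\ge C\psi'$ on $[0,C]$. For $C$ large, $g+\psi(s)$ is a supersolution, by ellipticity where $s\le C$ and by the coercivity of $G$ elsewhere. Similarly, $g-\psi(s)$ is a subsolution where $s\le1$. At $s=1$, it lies below the subsolution $g(y)-L_1-c_0\langle x-y\rangle\le g$. Taking their maximum in $\{s\le1\}$ gives a lower barrier at $y$. All these barriers are $L$-Lipschitz.

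Let $T$ be the supremum of the subsolutions lying below all upper barriers. It solves the problem by Perron's method \cite{CIL}. The function equal to $\max\{T,T(\cdot+z)-L|z|\}$ in $\Omega\cap(\Omega-z)$ and to $T$ elsewhere is a competitor, so $T$ is $L$-Lipschitz. The competitors $\inf g$ and $\inf g+c_0(\dist(x_0,\partial\Omega)-\langle x-x_0\rangle)$ give \eqref{grow}.

Finally, if $x$ is on the boundary of $\Omega\cap(\Omega-z)$, then one of $x$, $x+z$ lies on $\partial\Omega$ and the other within distance $|z|$ of it. So \eqref{tr} holds there, and it extends to the interior by Lemma~\ref{MP}.
\end{proof}

\subsection{The measure of an entire solution}

Let $T\in\cT_E$, let $X_s$ be the diffusion with generator $-\cM_T$ starting at $0$, and let $P_s=\nabla T(X_s)$. By Lemma~\ref{int}, $P_s$ is a bounded martingale, so it has a limit $P$. We denote by $\nu_T$ the law of $P$. We also have $\frac{d}{ds}\EE w(X_s)\le-c(\EE w(X_s))^2$, whence $\EE w(X_s)\le C/s$. It follows that $P\in(\conv E)\cap\partial K=E$. By the martingale property and the uniform convexity of $G$ on $K$,
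$$c\,\EE|P-P_s|^2\le\EE[G(P)-G(P_s)]=\EE w(X_s).$$
Moreover, $|b_T(X_s)-\nabla G(P)|\le C(|P-P_s|+w(X_s))$. Integrating this in $L^2$, we arrive at
\be\label{rate}
\EE w(X_s)\le C/s,\qquad\EE|P-P_s|^2\le C/s,\qquad\EE|X_s+s\nabla G(P)|^2\le Cs.
\ee

We use the support theorem in the following form \cite[Section~I.8]{B}. Consider an It\^o process with bounded drift and with bounded, uniformly positive diffusion matrix. During a unit time, it stays $\eta$-close to a given Lipschitz path from its starting point with probability at least $c$. Here $c$ depends only on these bounds, on $\eta$ and on the Lipschitz constant.

\begin{proposition}\label{meas}
The map $T\mapsto\nu_T$ is a homeomorphism from $\{T\in\cT_E;\ T(0)=0\}$ onto $\cP(E)$. Its inverse $\nu\mapsto T_\nu$ satisfies $\nabla T_\nu\in\conv\supp\nu$, formula \eqref{blow}, and the last assertion of Corollary~\ref{cor}.
\end{proposition}

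\begin{proof}
The law of $P_s$ depends continuously on $T$, and \eqref{rate} is uniform. So the map is continuous, and its domain is compact. The variable $P_s$ is a conditional expectation of $P$, and $X_s$ has full support. Hence the closure of $\nabla T(\R^N)$ lies between $\supp\nu_T$ and its convex hull. As $T$ is concave, this gives \eqref{blow}. It remains to prove that the map is bijective.

{\it Step 1: injectivity, up to an identification of limits.} Let $T_1$ and $T_2$ have the same measure. Couple their diffusions $X^1$, $X^2$ so that they have the same limit $P$. Put $h=T_1-T_2$. By \eqref{cvx} and the comment after it, both $\cM_{T_1}h$ and $-\cM_{T_2}h$ are at least $c|\nabla h|^2$. It\^o's formula, the concavity of $T_1$ and $T_2$, and \eqref{rate} give
\be\label{ito}
\begin{aligned}
\EE\int_0^s\big(\cM_{T_1}h(X^1_r)-\cM_{T_2}h(X^2_r)\big)dr&=\EE\big[h(X_s^2)-h(X_s^1)\big]\\
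&\le\EE\big[(P_s^1-P_s^2)\cdot(X_s^2-X_s^1)\big]\le C.
\end{aligned}
\ee
So the drift part of $h(X^i_s)$ converges in $L^1$, and its martingale part in $L^2$. Let $h_i$ be the limit of $h(X_s^i)$. If $h_1=h_2$ almost surely, the left side of \eqref{ito} tends to $0$. Then $\nabla h$ vanishes along $X^1$, hence everywhere, and $T_1=T_2$.

{\it Step 2: $h_1=h_2$.} Fix $\eta>0$ and a large $R$, and let $v=\nabla G(P)$ and $x_i=X^i_{s/2}$. By \eqref{rate}, with probability at least $1-C/R$, one has for $i=1,2$
$$|G(\nabla T_i(x_i))|\le R/s,\quad|\nabla T_i(x_i)-P|\le R/\sqrt s,\quad|X^i_r+rv|\le R\sqrt s\ \hbox{ for }r=s/2,\ s,\ 2s.$$
Consider the tubes $Q_j(P)=\{-rv+z;\ s\le r\le2s,\ |z|\le jR\sqrt s\}$. For $y\in Q_3(P)$, we have
$$-d(x_i-y)\le T_i(y)-T_i(x_i)\le\nabla T_i(x_i)\cdot(y-x_i).$$
Both bounds equal $P\cdot(y-x_i)+O_R(1)$ for large $s$. For the left one, this follows from $\nabla d(v)=P$ and the homogeneity of $d$. For the right one, use $|v\cdot(q-P)|\le|G(q)|+C|q-P|^2$. By concavity,
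\be\label{tube}
|\nabla T_1-P|+|\nabla T_2-P|\le C_R/\sqrt s\quad\hbox{in }Q_2(P).
\ee

Let $\Gamma_s$ be the closed, deterministic set of points $x$ with the following property. There are $p\in E$ and $y\in\R^N$ such that \eqref{tube} holds with $p$ in place of $P$, and
$$|x+s\nabla G(p)|\le R\sqrt s,\qquad|y+2s\nabla G(p)|\le R\sqrt s,\qquad|h(y)-h(x)|\ge2\eta.$$
In $Q_2(p)$, \eqref{ent} gives $|b_{T_1}-\nabla G(p)|\le C_R/\sqrt s$. Start the diffusion of $T_1$ at $x\in\Gamma_s$, view it in the frame moving with velocity $-\nabla G(p)$, and rescale time by $s$ and space by $\sqrt s$. Its drift is then bounded as long as it stays in the tube. By the support theorem and \eqref{tube}, after time $s$ it is at a point where $|h-h(y)|\le\eta$, with probability at least $c(R,\eta)$. By the Markov property,
$$c(R,\eta)\,\mathbb{P}(X_s^1\in\Gamma_s)\le\mathbb{P}\big(|h(X^1_{2s})-h(X^1_s)|\ge\eta\big)\to0.$$
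Therefore $\mathbb{P}(|h(X_{2s}^2)-h(X_s^1)|\ge2\eta)\le C/R+o(1)$, and $h_1=h_2$.

{\it Step 3: surjectivity.} The image is compact. It thus suffices to reach $\sum_{i=1}^nm_i\delta_{p_i}$, with distinct $p_i\in E$ and $m_i>0$. For $a\in\R^n$, let
$$\overline T_a=\min_i(p_i\cdot x+a_i),\qquad\underline T_a=-\alpha^{-1}\log\sum_ie^{-\alpha(p_i\cdot x+a_i)}.$$
The first function is a supersolution. The gradient of the second is a weighted mean of the $p_i$, and its Hessian is $-\alpha$ times their covariance matrix. If $J$ is the trace of this matrix, then $F[\underline T_a]\le-cJ+C\alpha J\le0$ for a small fixed $\alpha$. By Perron's method, the largest subsolution $T^a$ below $\overline T_a$ is a solution, and
\be\label{soft}
\underline T_a\le T^a\le\overline T_a.
\ee
As $T^a(\cdot+z)-\max_ip_i\cdot z$ is a competitor, $\nabla T^a\in\conv\{p_i\}$. So $\nu_{T^a}=\sum\nu_i(a)\delta_{p_i}$. Likewise $|T^a-T^{a'}|\le|a-a'|$, so the $\nu_i$ are continuous.

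Let $X$ be the diffusion of $T^a$. On $\{P=p_i\}$, one has $X_s/s\to-\nabla G(p_i)$ in probability. Since $\nabla G(p_i)\cdot(p_j-p_i)<0$ for $j\ne i$, \eqref{soft} shows that $(T^{a'}-T^a)(X_s)\to a_i'-a_i$ there. By \eqref{cvx}, this bounded process is a submartingale. Hence
$$T^{a'}(0)-T^a(0)\le\sum\nu_i(a)(a_i'-a_i).$$
Exchanging $a$ and $a'$, we see that $a\mapsto T^a(0)$ is $C^1$ with gradient $(\nu_i(a))$. The function $T^a(0)-\sum m_ia_i$ is unchanged when the same constant is added to all $a_i$, and it is at most $\min a_i-\sum m_ia_i$. So it attains its maximum. At a maximum point, $\nu_i(a)=m_i$ for all $i$. Finally, \eqref{soft} gives the last assertion of Corollary~\ref{cor}.
\end{proof}

\section{Existence and uniqueness of curved fronts}

\subsection{Sub- and supersolutions}

Let $L\ge1$, and let $T$ be an $L$-Lipschitz function in $\R^N$. Constants now depend on $L$. To a large parameter $\sigma$ we attach
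$$\Lambda=\sigma^{0.01},\quad\delta=\sigma^{-2},\quad r=\sigma^{1/3},\quad\theta=\sigma^{0.8},\quad\varrho=\sigma^{0.7},\quad\eps=\Lambda/\sqrt\theta=\sigma^{-0.39},$$
and the truncated profile
$$\Phi_\sigma(\zeta,x;q,M)=\beta(\zeta/\Lambda)\big(W+\chi:M\big)(\zeta,x;q)+\big(1-\beta(\zeta/\Lambda)\big)\mathbf{1}_{\{\zeta<0\}}.$$
With $T_r=\rho_r*T$, define
$$U^+_\sigma[T](t,x)=\Phi_\sigma\big(T_r(x)-t,x;\nabla T_r(x),D^2T_r(x)\big)+\delta.$$

For the subsolution, let $\ell$ be the Legendre transform of $G$, and let $\cB=\{\nabla G(p);\ |p|\le L+2\}$. Take $\iota\in C_c^\infty(\R)$ with $|\iota|\le1$ and $\iota(s)=s$ near $0$. Recall that $w=-G(\nabla T)$, and set
$$\tilde T=T+\iota(\varrho w),\qquad\tilde M_{ij}=\sigma^{-3/4}\iota(\sigma^{3/4}\partial_{ij}\tilde T).$$
For $b\in\cB$, let $y=x-\theta b$, $\zeta_b=\tilde T(y)+\theta\ell(b)-t$, and
$$\Psi_b=\Phi_\sigma\big(\zeta_b,x;\nabla\tilde T(y),\tilde M(y)\big)-\delta\big(1+\beta(\zeta_b/\Lambda)\big),\qquad U^-_\sigma[T](t,x)=\max_{b\in\cB}\Psi_b.$$

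These functions are used only when $T$ solves \eqref{eff} in $\{T>t-0.9\sigma\}$. The phases $T_r-t$ and $\zeta_b$ differ from $T(x)-t$ by $O(\theta)$. So derivatives of $T$ matter only at distance at least $\sigma/(3L)$ from the complement of this set, and elsewhere the formulas reduce to constants. By Lemma~\ref{int}, all derivatives of $w$ are $O(1/\varrho)$ where $\varrho w\in\supp\iota$. Hence $\tilde T$ has bounded derivatives. Using also \eqref{om}, we have for large $\sigma$
\be\label{P}
\begin{array}{ll}
U_\sigma^+\ge\delta/2,\quad U_\sigma^-\le1-\delta&\hbox{everywhere},\\
U_\sigma^\pm=1\pm\delta&\hbox{where }T(x)\le t-\sigma/2,\\
U_\sigma^\pm=\pm\delta&\hbox{where }T(x)\ge t+\sigma/2.
\end{array}
\ee

The next statement is the key estimate. The time shift that it loses is small and does not depend on the length of the time interval.

\begin{proposition}\label{bar}
For each $L$, there is $S_0$ with the following property. Let $S\ge S_0$ and $t_1\le t_2$. Let $T$ be $L$-Lipschitz and solve \eqref{eff} in $\{T>t_1-S\}$, and let $0\le u\le1$ solve \eqref{eq} for $t>t_1$. Set
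$$\kappa_*=2\int_S^{S+(t_2-t_1)/2}\sigma^{-1.05}d\sigma\le\kappa_S:=40S^{-0.05}.$$
\begin{itemize}
\item[\rm(i)] If $u(t_1,\cdot)\le U_S^+[T](t_1,\cdot)$, then $u(t_2,\cdot)\le U_S^+[T](t_2+\kappa_*,\cdot)$.
\item[\rm(ii)] Assume that $E=\Sigma$ or that
\be\label{G}
T(x+z)-T(x)\le d_E(z)+\mu_0|z|+L\quad\hbox{for }x,\ x+z\in\{T>t_1-S\}.
\ee
If $u(t_1,\cdot)\ge U_S^-[T](t_1,\cdot)$, then $u(t_2,\cdot)\ge U_S^-[T](t_2-\kappa_*,\cdot)$.
\end{itemize}
\end{proposition}

\begin{proof}
We take $S_0$ large, in particular so that $\kappa_S\le1/3$. Let
$$\sigma(t)=S+\min\{t-t_1,t_2-t\},\qquad\kappa(t)=\int_{t_1}^t\sigma(s)^{-1.05}ds.$$
We show that $U^\pm_{\sigma(t)}[T](t\pm\kappa(t),x)$ are a supersolution and a viscosity subsolution of \eqref{eq} on each half of $[t_1,t_2]$. The comparison principle then gives the result. Primes denote derivatives in $t$, and $|\sigma'|=1$.

{\it Step 1: the tails.} Where the phase satisfies $|\zeta|\ge\Lambda$, the function $\Phi_\sigma-\mathbf{1}_{\{\zeta<0\}}$ and its derivatives are $O(e^{-c\Lambda})$. By (F3), the term $\delta$ (resp. $-\delta(1+\beta)$) contributes at least $\lambda\delta$ with the right sign, while its derivatives are $O(\delta/\Lambda)$. So the desired strict inequality holds there, for $U^+$ and for each $\Psi_b$.

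Where $|\zeta|<\Lambda$, one has $\Phi_\sigma=\Phi:=W+\chi:M$, and it suffices to prove
\be\label{goal}
\pm\cN\Phi\ge\tfrac14\kappa'|W_\zeta|-C\sigma^{-10},
\ee
with the upper sign for the supersolution. Indeed, when $|\zeta|$ exceeds a fixed constant, the term $\delta$ (resp. $-2\delta$) contributes at least $\lambda\delta/2$ with the right sign. Otherwise it contributes $O(\delta)$, but then $|W_\zeta|\ge c$ and $\kappa'\gg\delta$.

{\it Step 2: the supersolution.} Here $\varphi=T_r-\kappa$. Let
$$J=\int\rho_r(z)|\nabla T(x-z)-\nabla T_r(x)|^2dz.$$
Jensen's inequality and the uniform convexity of $F$ on compact sets give $F[T_r]\le-cJ$. Each of $D^jT_r$ ($j\ge2$) and $\partial_rD^jT_r$ ($j\ge0$) is an integral of $\nabla T$ against a kernel with zero mean. By the Cauchy-Schwarz inequality,
$$|D^jT_r|\le Cr^{1-j}\sqrt J\quad(j\ge2),\qquad|\partial_rD^jT_r|\le Cr^{-j}\sqrt J\quad(j\ge0).$$
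As $|r'|\le r^{-2}$, we get $|\varphi_t+\kappa'|+\Theta\le Cr^{-2}\sqrt J$. By \eqref{RF}, $\cR\ge cJ$. So the braces in Lemma~\ref{cons} are at least
$$cJ+\tfrac12\kappa'-C\Lambda r^{-2}\sqrt J\ge\tfrac12\kappa'-C\Lambda^2r^{-4}\ge\tfrac14\kappa'.$$
This proves \eqref{goal}, and hence (i).

{\it Step 3: the maximum defining $U^-$ selects flat points.} Fix $(t,x)$ and a maximizer $b$. It is enough to show that $\cN\Psi_b<0$ at $(t,x)$. By Step~1, we may assume that $|\zeta_b|<\Lambda$. Then $\Psi_b<1-\delta$, so $\zeta_{b'}>-2\Lambda$ for all $b'\in\cB$. Thus
\be\label{amin}
T(x-\theta b')+\theta\ell(b')\ge T(y)+\theta\ell(b)-4\Lambda\quad\hbox{for all }b'\in\cB.
\ee
Let $p=\nabla\ell(b)$. If $|p|>L+1$, then $b'=b-sp/|p|$ belongs to $\cB$ for a small fixed $s>0$. It lowers the left side of \eqref{amin} by at least $c\theta$, which is impossible. So $|p|\le L+1$, and $b$ is at distance at least $c$ from $\partial\cB$. Taking $b'=b-z/\theta$ yields
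\be\label{below}
T(y+z)\ge T(y)+p\cdot z-5\Lambda\quad\hbox{for }|z|\le\sqrt\theta.
\ee

\begin{claim}\label{cl}
At $y$, one has $|\nabla T-p|\le C\eps$, $|D^jT|\le C_j\eps^j$ for $j\ge2$, and $|(b\cdot\nabla)D^jT|\le C_j\eps^{j+2}$ for $j\ge1$.
\end{claim}

The claim is proved below. Since $w=F(D^2T,\nabla T)-F(0,\nabla T)$, it implies that $|D^jw|\le C_j\eps^{j+2}$ and $|(b\cdot\nabla)D^jw|\le C_j\eps^{j+4}$ at $y$, for $j\ge0$.

{\it Step 4: the subsolution.} As $\varrho\eps^2$ and $\sigma^{3/4}\eps^2$ are small, the truncations by $\iota$ are inactive near $y$. So Lemma~\ref{cons} applies to
$$\varphi(t,x)=(T+\varrho w)(x-\theta b)+\theta\ell(b)+\kappa,$$
and $|q-p|\le C\eps$, $|M|\le C\eps^2$, $\Theta\le C\eps^3$. By \eqref{cvx}, Lemma~\ref{int} and Taylor's formula,
$$c\varrho|D^2T|^2\le\varrho\cM_Tw\le F(M,q)\le C\varrho\eps^4+C\varrho^2\eps^6\le C\eps^2.$$
In particular, $q$ is close to $\partial K$. If \eqref{G} holds, then \eqref{below} shows that $\dist(p,\conv E)\le\mu_0+C\eps$. By \eqref{mu0}, $H(q)=\hat H(q)$, and this is also true when $E=\Sigma$. Then \eqref{RF} gives
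$$-C\eps^2\le\cR\le-c\varrho|D^2T|^2+C\eps^4.$$
Next,
$$\varphi_t=\theta'\big(\ell(b)-b\cdot\nabla T-\varrho\,b\cdot\nabla w\big)+\varrho'w+\kappa'.$$
Here $\ell(b)-b\cdot\nabla T=w+O(|\nabla T-p|^2)=w+O(|q-p|^2+\varrho^2\eps^6)$. Since $|\theta'|+|\varrho'|\le C\sigma^{-0.2}$ and $\sigma^{-0.2}\varrho\eps^4=\sigma^{-1.06}$, we find
$$|\varphi_t-\kappa'|\le C\sigma^{-0.2}\big(|D^2T|+|q-p|^2\big)+C\sigma^{-1.06}.$$
To control $|q-p|^2$, we use that the derivative of $\Psi_b$ in $b$ vanishes. This reads
$$(W_\zeta+\chi_\zeta:M)(p-q)=MW_q+\chi:D^3\varphi.$$
Together with \eqref{om}, it gives $|W_\zeta||q-p|^2\le C\eps^3\omega^\gamma\le C\Lambda\eps^3|W_\zeta|+\sigma^{-10}$. Note that $\Lambda\eps^3=\sigma^{-1.16}$. Lemma~\ref{cons} now yields
$$\cN\Phi\le|W_\zeta|\big(-c\varrho|D^2T|^2+C\sigma^{-0.2}|D^2T|-\kappa'+C\sigma^{-1.06}\big)+C\sigma^{-10}.$$
The first two terms in the parentheses add up to at most $C\sigma^{-0.4}/\varrho=C\sigma^{-1.1}$. As $\kappa'=\sigma^{-1.05}$, this proves \eqref{goal}, and hence (ii).
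\end{proof}

\begin{proof}[Proof of Claim~\ref{cl}]
In the frame moving with velocity $b=\nabla G(p)$, the equation becomes parabolic. For $-\eps^{-2}\le s\le0$ and $|z|\le\sqrt\theta$, let
$$Z(s,z)=T(y+z+sb)-T(y)-p\cdot z-s\ell(b)+6\Lambda.$$
Then
\be\label{par}
Z_s+F(D^2Z,p+\nabla Z)-G(p)-b\cdot\nabla Z=0.
\ee
By Lemma~\ref{int}, $D^2Z\le(C/\sigma)I$ and $Z_s=b\cdot\nabla T-\ell(b)\le G(\nabla T)\le C/\sigma$. Hence $Z\ge0$ by \eqref{below}. Since $\theta/\sigma$ is small, semiconcavity and nonnegativity give
$$Z(s,z)\le2Z(s,0)+1\ \hbox{ for }|z|\le\sqrt\theta,\qquad Z(s,z)\ge\tfrac12Z(s,0)-1\ \hbox{ for }|z|\le\sqrt\theta/2.$$
Suppose that $Z(s_0,0)\ge16\Lambda$ for some $s_0$. For a suitable $C$, the function $7\Lambda(1-4|z|^2/\theta)-C\eps^2(s-s_0)$ is a subsolution of \eqref{par} in $[s_0,0]\times B(0,\sqrt\theta/2)$. It lies below $Z$ on the parabolic boundary. So $6\Lambda=Z(0,0)\ge7\Lambda-C$, which is false for large $\sigma$. Therefore $0\le Z\le33\Lambda$. By semiconcavity, $|\nabla Z|\le C\eps$ for $|z|\le\sqrt\theta/2$. The equation $\cM_T\nabla T=0$, used on unit balls, then gives $|D^2Z|\le C\eps$ for $|z|\le1/\eps$.

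Let $\hat Z(s,z)=Z(s/\eps^2,z/\eps)$ in $[-1,0]\times B(0,1)$. The components of $\nabla\hat Z$ are bounded. They solve a linear parabolic equation with diffusion matrix $-F_M$ and drift $(F_q-b)/\eps$, both evaluated at $(\eps^2D^2\hat Z,p+\eps\nabla\hat Z)$. The drift is bounded, and the diffusion matrix is within $C\eps$ of a constant matrix. The interior $L^m$ estimates \cite{Li}, with a fixed $m>N+2$, bound $\nabla\hat Z$ and $D^2\hat Z$ in a H\"older norm. The coefficients are smooth functions of these two quantities, uniformly in $\eps$. So the Schauder estimates bound all derivatives of $\nabla\hat Z$ at $(0,0)$. Scaling back gives the claim.
\end{proof}

\subsection{Fitting the initial data}

For $T\in\cT_E$, we call $(k_n)\subset\Z^N$ a \emph{flat sequence with slope $p$} if $T(k_n+x)-T(k_n)\to p\cdot x$ locally uniformly. Necessarily $p\in E$. By \eqref{ent}, if $w(x_n)\to0$ and $k_n-x_n$ is bounded, then a subsequence of $(k_n)$ is flat. Hence a front $u$ with arrival time $T$ satisfies \eqref{fol} if and only if
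\be\label{fol2}
u(t+T(k_n),x+k_n)\to U(p\cdot x-t,x;p)\quad\hbox{locally uniformly}
\ee
for every flat sequence. We then say that $u$ \emph{follows} $T$.

Near the corners, the phase of a solution is known only up to a bounded error. To start Proposition~\ref{bar}, we shift the data there by a large constant, and we show that this has no effect in the limit.

Let $T\in\cT_E$, and let $\vartheta$ be smooth and bounded, with bounded derivatives. Let $m<\sup T$, and let $\phi$ be smooth and bounded with $|\nabla\phi|+|D^2\phi|\le\eta$. For small $\eta$, Lemma~\ref{dir} applies to the convex set $\{T>m\}$ and to $g=m+\vartheta+\phi$. We denote the solution by $T[m,\phi]$. By convexity and $G(0)<0$, the functions $(1\pm C\eta)T+\phi$ are a supersolution and a subsolution. So Lemma~\ref{MP} gives, in $\{T\ge m\}$,
\be\label{pert}
|T[m,\phi]-T-\phi|\le\|\vartheta\|_\infty+C\eta(T-m),\qquad|T[m,\phi]-T|\le\|\vartheta\|_\infty+\|\phi\|_\infty.
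\ee
We use \eqref{tr} with $\tau=T+\phi$. It follows that, for small $\eta$, $T[m,\phi]$ is $L$-Lipschitz and satisfies the inequality in \eqref{G} in $\{T>m\}$, with $L$ depending only on $\vartheta$.

\begin{lemma}\label{init}
Let $T$ and $\vartheta$ be as above, and let $0\le Y(t,x)\le1$ satisfy \eqref{arr} with $\tau=T$. Assume that, along every flat sequence with slope $p$, one has locally uniformly
$$\vartheta(k_n+x)-\vartheta(k_n)\to0,\qquad Y\big(t+T(k_n)+\vartheta(k_n),x+k_n\big)\to U(p\cdot x-t,x;p).$$
Let $S\ge S_0(L)$. Then there are $C_2$ and, for all large real $n$, functions $T_n^\pm$ with the following properties. They satisfy the assumptions of Proposition~\ref{bar}, including \eqref{G}, with initial time $t_n:=-n+C_2$. Moreover,
\be\label{ini}
U_S^-[T_n^+](t_n,\cdot)\le Y(t_n,\cdot)\le U_S^+[T_n^-](t_n,\cdot),
\ee
and $T_n^\pm-T[-n,0]\to0$ locally uniformly as $n\to\infty$.
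\end{lemma}

\begin{proof}
Let $\delta=S^{-2}$. Choose $C_3>0$ such that $Y\le\delta/2$ for $T-t\ge C_3$ and $Y\ge1-\delta$ for $t-T\ge C_3$. Put $C_1=C_3+\|\vartheta\|_\infty+S$ and $C_2=C_1+\|\vartheta\|_\infty+S$. By concavity,
\be\label{B}
B(x):=T(x)+d(-x)-T(0)\ge\big(1-\hat H(\nabla T(x))\big)d(-x)\ge c\,w(x)|x|.
\ee
Let $\phi_n=\rho*\min\{1,n^{-3/4}B\}$, whose derivatives are $O(n^{-3/4})$. Define $\Omega_n=\{T>-n\}$ and $T_n^\pm=T[-n,\pm C_1\phi_n]$. Outside $\Omega_n$, one has $T_n^\pm\le t_n-S$. So the assumptions of Proposition~\ref{bar} hold for large $n$.

{\it Step 1: convergence.} By comparison, $T_n^-\le T[-n,0]\le T_n^+$. Let $d_n$ be the mollification of $d(-x)$ at scale $\sqrt n$. Then $d_n\ge d(-x)$, $d_n(0)\le C\sqrt n$ and $F[-d_n]\le Cn^{-1/2}$. By \eqref{cvx} and \eqref{MT}, for large $C$ the function
$$B_n=T_n^-+d_n+Cn^{-1/2}(T_n^-+n)+C$$
satisfies $\cM_{T_n^-}B_n\ge0$ in $\Omega_n$. It also satisfies $B_n\ge n^{3/4}\phi_n$ on $\partial\Omega_n$. Lemma~\ref{MP} gives $T_n^+-T_n^-\le2C_1n^{-3/4}B_n$. This is $O(n^{-1/4})$ on bounded sets.

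{\it Step 2: the proof of \eqref{ini}.} Suppose that the second inequality fails at points $x_n$, along a sequence $n\to\infty$. By \eqref{P}, $T(x_n)<t_n+C_3$ and $T_n^-(x_n)>t_n-S/2$. So $x_n\in\Omega_n$, $T(x_n)+n$ is bounded, and \eqref{pert} gives
$$t_n-S/2<T(x_n)-C_1\phi_n(x_n)+\|\vartheta\|_\infty+o(1)<t_n+C_1(1-\phi_n(x_n))-S+o(1).$$
Hence $\phi_n(x_n)$ stays away from $1$. If the first inequality fails, then $T(x_n)>t_n-C_3$ and $T_n^+(x_n)<t_n+S/2$, and we reach the same conclusions.

In both cases, $B(x_n)\le n^{3/4}$ and $|x_n|\ge cn$, so $w(x_n)\to0$ by \eqref{B}. Take lattice points $k_n$ at bounded distance from $x_n$. Along a subsequence, $(k_n)$ is flat with some slope $p$, and $T(k_n)+n\to a$, $\vartheta(k_n)\to\vartheta_\infty$, $\phi_n(k_n)\to\phi_\infty\ge0$. The limits of $T_n^\pm(k_n+\cdot)+n$ solve \eqref{eff} in $\{p\cdot x+a>0\}$, are bounded from below, and are constant on the boundary. By Lemma~\ref{MP}, they equal $p\cdot x+a+\vartheta_\infty\pm C_1\phi_\infty$.

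For an affine function $T_\infty$ with slope $p\in E$, one has $w=0$ and $\zeta_b\ge T_\infty(x)-t$, with equality for $b=\nabla G(p)$. So the definitions give
\be\label{aff}
\delta/2\le\pm\big(U_S^\pm[T_\infty](t,x)-U(T_\infty(x)-t,x;p)\big)\le3\delta.
\ee
On the other hand, $Y(t_n,k_n+x)\to U(p\cdot x+a+\vartheta_\infty-C_2,x;p)$. Since $U$ is decreasing in $\zeta$, both inequalities in \eqref{ini} hold at $x_n$ for large $n$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

We first recall the sliding argument of \cite{BH} in the form we need.

\begin{lemma}\label{slide}
Let $u$ and $\tilde u$ be fronts with the same arrival time $\tau$. There is $a_*\in\R$ such that $u(\cdot+a,\cdot)\ge\tilde u$ for all $a\ge a_*$. Moreover, along some sequence $(k_n)\subset\Z^N$, the functions $u(t+a_*+\tau(k_n),x+k_n)$ and $\tilde u(t+\tau(k_n),x+k_n)$ have the same limit.

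If $\tau(x)=p\cdot x$ with $p\in\Sigma$, then $u=U(p\cdot x+a-t,x;p)$ for some $a\in\R$.
\end{lemma}

\begin{proof}
Write $u_a=u(\cdot+a,\cdot)$. Suppose that, wherever $\tilde u>u_a$, both values lie in $[0,u_*]$ or both lie in $[1-u_*,1]$. Then $(\tilde u-u_a)^+$ is a bounded entire subsolution of $\partial_t-\Delta+\lambda$, so it vanishes. This applies for all large $a$. Let $a_*$ be the least number such that $u_a\ge\tilde u$ for all $a\ge a_*$. Take $R$ large. If $u_{a_*}-\tilde u$ had a positive infimum on $\{|t-\tau(x)|\le R\}$, the same remark would apply for $a$ near $a_*$, because $u_t$ is bounded. So the infimum is $0$. Translate along a minimizing sequence and pass to the limit. The two limits coincide, by the strong maximum principle and forward uniqueness.

Let now $\tau=p\cdot x$, $k\in\Z^N$ and $\tilde u=u(t+p\cdot k,x+k)$. We obtain a front with arrival time $p\cdot x$ such that $u_\infty(t+a_*,x)=u_\infty(t+p\cdot k,x+k)$. Iterating this identity forces $a_*=0$. Thus $u\ge\tilde u$, and replacing $k$ by $-k$ gives $u=\tilde u$. Finally, apply the first part to $u$ and $U(p\cdot x-t,x;p)$. Both are invariant under the translations involved, so they differ by a shift in time.
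\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Concavity was shown after Lemma~\ref{int}, and $\inf|D^2T|=0$ by \eqref{ent} and \eqref{rate}.

Apply Lemma~\ref{init} with $\vartheta=0$ and $Y=W(T(x)-t,x;\nabla T(x))$. Then $T[-n,0]=T$ in $\Omega_n$, and $L$ does not depend on $T$. Let $u_j$ be the solution of \eqref{eq} with $u_j(-j,\cdot)=Y(-j,\cdot)$. A subsequence converges to an entire solution $V$. Given $S$, we take $n=j+C_2$, apply Proposition~\ref{bar} and let $j\to\infty$. This gives
\be\label{sand}
U_S^-[T](t-\kappa_S,x)\le V(t,x)\le U_S^+[T](t+\kappa_S,x)\quad\hbox{for all }(t,x)\hbox{ and all }S\ge S_0.
\ee
By \eqref{P}, $V$ is a front with arrival time $T$. Passing to the limit along a flat sequence, using \eqref{aff} and letting $S\to\infty$, we obtain \eqref{fol2}. So $V$ follows $T$.

Let $u$ and $\tilde u$ both follow $T$, and apply Lemma~\ref{slide}. Along a subsequence, $T(k_n+\cdot)-T(k_n)$ converges to some $T_\infty\in\cT_E$. The corresponding limits $u_\infty$, $\tilde u_\infty$ satisfy \eqref{fol} for $T_\infty$, and $u_\infty(\cdot+a_*,\cdot)=\tilde u_\infty$. Since $T_\infty$ has a flat sequence, $a_*=0$. By symmetry, $u=\tilde u$. The case $\tilde u=u$ gives $u_t\ge0$, and the strong maximum principle gives $u_t>0$.
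\end{proof}

By uniqueness, one has
\be\label{equi}
V_{T(\cdot+k)-a}(t,x)=V_T(t+a,x+k)\quad\hbox{for }k\in\Z^N,\ a\in\R.
\ee

\section{Classification and stability}

\subsection{Proof of Theorem~\ref{th2}}

In this subsection, $u$ is a front which satisfies \eqref{FE}, or an arbitrary front if $E=\Sigma$.

\begin{lemma}\label{O1}
Some $T\in\cT_E$ is an arrival time of $u$.
\end{lemma}

\begin{proof}
If $E\ne\Sigma$, we first improve $\tau$. Let $\mu>0$ be small. By \eqref{FE}, the function $\inf_y\{\tau(y)+d_E(x-y)+\mu|x-y|\}$ is at bounded distance from $\tau$. Mollifying it on a large scale, we may assume that $\dist(\nabla\tau,\conv E)\le\mu$ and $|D^2\tau|\le\mu$.

In all cases, $\inf\tau=-\infty$. Otherwise $u\le u_*$ for all very negative times, and (F3) would give $u\equiv0$. For large $n$, let $\Omega_n$ be the set of points at distance more than $1$ from $\{\tau\le-n\}$. Let $T_n$ be given by Lemma~\ref{dir} with $g=-n$. Below, no constant depends on $n$.

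Fix a large $S$, and let $\delta=S^{-2}$ and $t_1=-n+S$. In $\Omega_n$, one has $\tau>-n$, so $u(t_1-C,\cdot)\le\delta/2$ for large $C$. Outside $\Omega_n$, one has $U_S^+[T_n](t_1,\cdot)>1$. Thus $u(t_1-C,\cdot)\le U_S^+[T_n](t_1,\cdot)$. By Proposition~\ref{bar}(i) and \eqref{P}, $u(t-C,x)\le\delta$ whenever $t_1\le t\le T_n(x)-S$. Hence
$$T_n\le\tau+C\quad\hbox{in }\Omega_n.$$

If $E\ne\Sigma$, then $F[\tau]\le C\mu$ with $C$ independent of $\mu$. So $(1-C'\mu)\tau$ is a subsolution, with $C'$ independent of $\mu$. By Lemma~\ref{MP}, $T_n+n\ge(1-C'\mu)(\tau+n)-C$ in $\Omega_n$. For small $\mu$, the second part of Lemma~\ref{dir} now shows that $T_n$ satisfies \eqref{G}, after increasing $L$ and $S$.

By \eqref{P} and \eqref{grow}, $U_S^-[T_n](t_1,x)$ is negative unless $x$ is at bounded distance from $\{\tau\le-n\}$. At such points, $u(t_1+C,x)\ge1-\delta$ for large $C$. Proposition~\ref{bar}(ii) then gives $u(T_n(x)+S+C,x)\ge1-\delta$. Hence $\tau\le T_n+C$.

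A subsequence of $(T_n)$ therefore converges to a Lipschitz solution $T$ in $\R^N$, with $T-\tau$ bounded. By the remarks around \eqref{ent}, $T\in\cT_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
In view of Proposition~\ref{meas} and \eqref{equi}, only the first assertion is left. Clearly $V_T\in\cF_E$.

{\it Step 1: surjectivity.} Let $T$ be given by Lemma~\ref{O1}. Let $\vartheta_0(x)$ be the least $s$ such that $u(T(x)+s,x)=W(0,x;\nabla T(x))$. It is a bounded Borel function. Set $\vartheta=\rho*\vartheta_0$. Along a flat sequence with slope $p$, every limit of $u(t+T(k_n),x+k_n)$ has arrival time $p\cdot x$. By Lemma~\ref{slide}, it equals $U(p\cdot x+a-t,x;p)$ for some $a$. Since $U_\zeta<0$, the functions $\vartheta_0(k_n+\cdot)$ and $\vartheta(k_n+\cdot)$ converge locally uniformly to $a$ along the same subsequence. So Lemma~\ref{init} applies with $Y=u$.

By \eqref{pert}, a subsequence of $T[-n,0]$ converges to a solution $T^*$ at bounded distance from $T$. Thus $T^*\in\cT_E$, and $T^*$ does not depend on $S$. Lemma~\ref{init} and Proposition~\ref{bar} give \eqref{sand} for $u$ and $T^*$, for all large $S$. As before, this implies that $u$ follows $T^*$. Hence $u=V_{T^*}$.

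{\it Step 2: injectivity.} Assume that $V_T=V_{\tilde T}$. Then $h=\tilde T-T$ is bounded. A concave function at bounded distance from an affine function is affine. So $T$ and $\tilde T$ have the same flat sequences, and $h\to0$ along them by \eqref{fol2}. In other words, $h(x)\to0$ as $G(\nabla T(x))\to0$. Let $X$ be the diffusion of $T$ starting at any point $x$. By \eqref{cvx} and \eqref{rate}, $h(x)\le\EE h(X_s)\to0$. By symmetry, $h=0$.

{\it Step 3: continuity.} If $T_j\to T$, then \eqref{sand} passes to the limit, because $L$ does not depend on $j$. So every limit of $V_{T_j}$ follows $T$, and $V_{T_j}\to V_T$. Conversely, let $V_{T_j}\to V_T$. Then $V_{T_j}(0,0)$ stays away from $0$ and $1$, so $T_j(0)$ is bounded by \eqref{sand} and \eqref{P}. Compactness and Step~2 give $T_j\to T$.
\end{proof}

\subsection{Proofs of Theorem~\ref{th3} and Corollary~\ref{cor}}\label{s42}

We recall the definition of a transition front connecting $0$ and $1$ \cite{BH,H}. It is an entire solution $0<u<1$ for which $\R^N$ is divided, at each time, into two nonempty open sets $\Omega_t^\pm$ and their common boundary $\Gamma_t$, with the following properties.
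\begin{itemize}
\item $\Gamma_t$ lies in a bounded number of graphs.
\item For each $R$, both sets $\Omega_t^\pm$ contain a ball of radius $R$ within a distance $C(R)$ of any point of $\Gamma_t$.
\item $u\to1$ in $\Omega_t^+$ and $u\to0$ in $\Omega_t^-$ as $\dist(x,\Gamma_t)\to\infty$, uniformly in $t$.
\end{itemize}
We also use the invasion property, which holds under (F3) and (H), see \cite[Section~1.1]{GHR} and the references there. It states that there are $u_1<1$ and $R_1$ such that a solution $0\le u\le1$ which is at least $u_1$ on a ball of radius $R_1$ converges to $1$ locally uniformly as $t\to+\infty$.
\vskip 0.3cm

\begin{proof}[Proof of Theorem~\ref{th3}]
The first assertion was proved in the previous subsection, where \eqref{FE} was not used for $E=\Sigma$.

Let $u$ be a transition front and $0<\eta<1/2$. If $u(t,x)\ge\eta$, there is a ball of radius $R_1$, within a distance $C(\eta)$ of $x$, on which $u(t,\cdot)\ge u_1$. By invasion and periodicity, there is $s_\eta$ such that
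$$u(t,x)\ge\eta\quad\Longrightarrow\quad u(t+s,x')\ge1-\eta\ \hbox{ for }s\ge s_\eta,\ |x'-x|\le1.$$
Since $0<u<1$, it follows that $\tau_0(x)=\inf\{t;\ u(t,x)\ge1/2\}$ is finite. It satisfies \eqref{arr} and has bounded oscillation on unit balls. So $u$ is a front with arrival time $\rho*\tau_0$, and $u=V_T$ for some $T\in\cT_\Sigma$.

By \eqref{equi}, compactness and Theorem~\ref{th2}, there is $c>0$ such that $c\le u\le1-c$ where $|t-T(x)|\le1$. Hence each $x$ is at bounded distance from $\Gamma_{T(x)}$. So there is $y$ with $|y-x|\le C$ and $u(T(x),y)<c$. As $u_t>0$, this forces $T(y)\ge T(x)+1$. Iterating, we see that the limit in \eqref{blow} is positive at some point $e_0$. Thus $\supp\nu_T\subset\{p\cdot e_0>0\}$.

Conversely, if $\supp\nu_T\subset\{p\cdot e_0>0\}$, then $e_0\cdot\nabla T\ge c>0$ by Proposition~\ref{meas}. The sets $\Gamma_t=\{T=t\}$ are uniformly Lipschitz graphs, and $\dist(x,\Gamma_t)$ is comparable to $|T(x)-t|$. So $V_T$ is a transition front.
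\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A concave periodic function of one variable is constant. So $T_\nu(\cdot+k)=T_\nu+a$ if and only if $k\cdot\nabla T_\nu\equiv a$. The closure of $\nabla T_\nu(\R^N)$ lies between $\supp\nu$ and its convex hull, so this holds if and only if $\supp\nu\subset\{p\cdot k=a\}$. The statement on $V_\nu$ follows from \eqref{equi} and the injectivity of $T\mapsto V_T$. The last assertion is part of Proposition~\ref{meas}.
\end{proof}

\subsection{Stability of the curved fronts}

\begin{proof}[Proof of Theorem~\ref{th4}]
We use the functions $T[m,\phi]$ with $\vartheta=0$. Fix $S\ge S_0$ and $\delta=S^{-2}$. Choose $C_3>|T(0)|$ such that $u_0\le\delta/2$ where $T\ge C_3$, and $u_0\ge1-\delta$ where $T\le-C_3$. Let $C_1=C_3+S$, $m=-C_1-S-1$, $\phi_n=\beta(|x|/n)$ and $T_n^\pm=T[m,\pm C_1\phi_n]$. We claim that, for large $n$,
\be\label{st}
U_S^-[T_n^+](-2\kappa_S,\cdot)\le u_0\le U_S^+[T_n^-](2\kappa_S,\cdot).
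\ee
Suppose that the second inequality fails at points $x_n$. As in Lemma~\ref{init}, $T(x_n)$ is bounded and $\phi_n(x_n)<1$. So $|x_n|\to\infty$. Translate by lattice points near $x_n$ and pass to a subsequence. Then $T$ converges to some $T_\infty$, and $u_0$ to $V_{T_\infty}(0,\cdot)$. By \eqref{pert}, $T_n^-$ converges in $\{T_\infty>m\}$ to $T_\infty-a$, for a constant $a\ge0$. By \eqref{sand},
$$V_{T_\infty}(0,\cdot)<V_{T_\infty}(a+\kappa_S,\cdot)\le U_S^+[T_\infty-a](2\kappa_S,\cdot),$$
which is a contradiction. The first inequality is proved in the same way. We fix $n$ such that \eqref{st} holds and drop the index.

Next, we show that $T^\pm-T\to0$ as $|x|\to\infty$ in $\{T>m\}$. Since $N\ge2$, one has $A(\nabla d):D^2d\ge c/d$. By \eqref{jet}, $Z=d+a_0\log d$ satisfies $F[Z]\le(a_0-c)/d+O(d^{-2})\le0$ for a small $a_0>0$ and large $|x|$. Hence $\cM_{T^-}(Z-T^-)\le-c|\nabla(Z-T^-)|^2$ there. So $e^{-\alpha(Z-T^-)}$ is a supersolution of $\cM_{T^-}$ for small $\alpha>0$. The bounded function $T^+-T^-$ vanishes on $\{T=m\}$ outside a ball. Also $T^-\le d+C$ and $T^-\le T\le T^+$ in $\{T>m\}$. Lemma~\ref{MP} gives, for large $|x|$,
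$$|T^\pm-T|\le T^+-T^-\le Ce^{-\alpha(Z-T^-)}\le C|x|^{-\alpha a_0}.$$

Finally, let $t_j\to+\infty$ and $x_j\in\R^N$. We apply Proposition~\ref{bar} to \eqref{st}, for every $S$. If $|T(x_j)-t_j|\to\infty$, then \eqref{P} shows that $u(t_j,x_j)-V_T(t_j,x_j)\to0$. Otherwise, along a subsequence, $T(k_j+\cdot)-t_j\to T_\infty\in\cT_E$, where $k_j$ are lattice points near $x_j$, and $|k_j|\to\infty$. Any limit of $u(t+t_j,x+k_j)$ lies between $U_S^-[T_\infty](t-3\kappa_S,x)$ and $U_S^+[T_\infty](t+3\kappa_S,x)$, for every large $S$. Hence it follows $T_\infty$ and equals $V_{T_\infty}$. By \eqref{equi} and Theorem~\ref{th2}, this is also the limit of $V_T(t+t_j,x+k_j)$. So $u(t_j,x_j)-V_T(t_j,x_j)\to0$ in this case too.
\end{proof}

\end{document}
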